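\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\B{\mathbb{B}}
\def\E{\mathbb{E}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cE{\mathcal{E}}
\def\Cov{\operatorname{Cov}}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Divergence of the viscosity in a magnetic field]{Divergence of the viscosity for a two-dimensional Hamiltonian fluid in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider particles in the plane with a repulsive pair potential of finite range, moving without noise in a constant perpendicular magnetic field, in thermal equilibrium at small activity. We prove that the Green--Kubo integral for the longitudinal viscosity is infinite for every nonzero value of the field. We also prove that it grows at least like a power along a sequence of frequencies. If the shear viscosity is finite, then the bulk viscosity at Laplace frequency $\lambda$ is at least of order $\lambda^{-1/5+\epsilon}$. No ergodic hypothesis is used.
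\end{abstract}

\maketitle

\section{Introduction}

For more than fifty years it has been believed that the transport coefficients of a two-dimensional fluid do not exist. The basic model is a gas of particles with pair forces, and the coefficients are defined by Green--Kubo formulas such as
\begin{equation}\label{GK}
\eta_l=\beta\int_0^\infty C_l(t)\,dt .
\end{equation}
Here $\beta$ is the inverse temperature and $C_l$ is the equilibrium autocorrelation function, per unit area, of the total normal stress with its conserved part removed \cite[Part I]{S}. The coefficient $\eta_l$ is the longitudinal viscosity. It is the sum of the shear viscosity $\eta$ and the bulk viscosity $\zeta$.

Alder and Wainwright \cite{AW} observed in simulations of hard disks that the velocity autocorrelation decays roughly like $1/t$. Mode-coupling theory explains this tail by products of two slow hydrodynamic modes. It predicts that integrals like \eqref{GK} diverge logarithmically \cite{PR,FNS}.

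The mathematical confirmations of this picture concern stochastic dynamics. Landim, Ram\'irez and Yau \cite{LRY} proved that the viscosity of a two-dimensional stochastic lattice gas grows at least like $\log\log t$. Related divergences are known for the asymmetric exclusion process \cite{LQSY,Y} and for a diffusion in a random flow \cite{CHT}. These proofs use the noise to control the resolvent of the generator. For deterministic dynamics, Mazur's inequality \cite{M} gives a divergence when the current overlaps with an extra conserved quantity, as in integrable systems. Prosen \cite{P} obtained finite lower bounds in one dimension from quadratically extensive, almost conserved quantities. Doyon \cite{D} developed this method with products of two conserved densities. Under assumptions on dynamical three-point functions he derived superdiffusion in one dimension; in two dimensions his inequality excludes subdiffusion but gives no divergence. To our knowledge, no Green--Kubo integral has been proved to diverge for an interacting Hamiltonian fluid in the plane.

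In this paper we settle the question for the viscosity when the fluid is placed in a magnetic field:
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=Bv_i^\perp-\sum_{j\ne i}\nabla V(x_i-x_j).
\end{equation}
Kubo formulas for the viscosity are used for such systems in the theory of electron fluids \cite{BGR} and in simulations of magnetized plasmas, where the shear integral appears to reach a plateau \cite{BRK}. The field destroys the conservation of momentum, so one might hope that it makes the viscosities finite. Theorem~\ref{thm1} shows that this never happens at small activity: $\eta_l=\infty$ for every $B\neq0$. Theorem~\ref{thm2} gives power-law lower bounds. The range of activities does not depend on $B$, so the field may be arbitrarily weak. The case $B=0$ is not covered and remains open.

The proof is based on the density of guiding centres $x_i+B^{-1}v_i^\perp$. In linearized form this is the field
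\[
N(\phi)=\sum_i\big(\phi(x_i)+B^{-1}v_i^\perp\cdot\nabla\phi(x_i)\big),
\]
known in fluid mechanics as the potential vorticity. Its time derivative is exactly the shear stress tested against \emph{second} derivatives of $\phi$. This is a microscopic form of a known fact. Linearized hydrodynamics in a magnetic field has a density mode with relaxation rate $|k|^4$ \cite{HKMS}, which Gromov, Lucas and Nandkishore \cite{GLN} traced to the conservation of dipole moment. We use the square of $N$ as an almost conserved quantity in the manner of \cite{P,D}, inside the variational formula for the resolvent as in \cite{LQSY,LRY}.

The exponents have a simple heuristic explanation. If the mode of $N$ with wave number $k$ relaxes at rate $|k|^s$, mode coupling suggests
\[
\zeta(\lambda)\approx\int_{|k|\le1}\frac{d^2k}{\lambda+|k|^s}\approx\lambda^{-(1-2/s)}\qquad(s>2).
\]
The expected value $s=4$ gives the exponent $1/2$. The two derivatives in the equation for $N$ give $s\ge2$ at once, and this is exactly the threshold. If the shear viscosity is finite, averaging the shear stress over a time of order $1/|k|$ gains a factor $|k|^{1/2}$. This leads to $s=5/2$ and to our exponent $1/5$. For $B=0$ the conservation laws contain only one derivative, and the same count stops at $s=3/2$.

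The main technical point is that the hypothesis on the shear viscosity concerns the wave number zero, whereas the equation for $N$ involves nonzero wave numbers. We pass from one to the other by an almost linear light cone and an iteration over time scales. Averaging a current in time while a slow factor stays almost fixed is also the idea behind the second-order Boltzmann--Gibbs principle \cite{GJ}. No mixing property of the dynamics is needed, because if time averages of the shear stress do not become small, then the shear viscosity is itself infinite.

Section 2 fixes the notation, and Section 3 defines the model and the viscosities. The results are stated in Section 4. In Section 5 we represent the Gibbs measure by a birth-and-death process and prove a space-time clustering estimate, Theorem~\ref{thm3}. Sections 6 and 7 contain the proofs of Theorems~\ref{thm1} and \ref{thm2}. The appendices contain the equilibrium computations and the thermodynamic limit.

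\section{Notations}

For an integer $L\ge100$ let $\T_L=\R^2/L\Z^2$. We write $|y|$ for the distance to the origin and $\B(y,r)$ for the closed disk of radius $r$ about $y$, with $\B(r)=\B(0,r)$. For $w\in\R^2$ put $w^\perp=(w_2,-w_1)$. For $k\in(2\pi/L)\Z^2$ let $e_k(x)=e^{ik\cdot x}$, and let $\widehat\phi(k)=\int e^{-ik\cdot x}\phi(x)\,dx$.

For a smooth function $\phi$ supported in $\B(1)$ and $1\le\ell\le L/100$ we set
\[
\phi_\ell(x)=\ell^{-1}\phi(x/\ell),
\]
regarded as a function on $\T_L$. We fix a smooth radial probability density $\theta$ supported in $\B(1)$ and put $\theta_y=\theta(\cdot-y)$. Note that $\frac12\le\widehat\theta(k)\le1$ for $|k|\le1$.

Expectation, covariance, joint cumulants and $L^p$ norms in equilibrium are denoted by $\E$, $\Cov$, $\kappa$ and $\|\cdot\|_p$. For real observables we write
\[
\ip{F}{G}=L^{-2}\Cov(F,G),\qquad \nn{F}^2=\ip{F}{F}.
\]
The constants $c,C>0$ may depend on the parameters of the model, on fixed test functions and on the auxiliary exponents $\epsilon,m,p$. They never depend on $L$ or on the scales $\ell,\tau,\lambda,D$.

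\section{The Dynamics}

We work on the torus, where the dynamics is an ordinary differential equation. The limit $L\to\infty$ is taken before the limit of long times.

\subsection{Deterministic dynamics}

The pair potential $V:\R^2\setminus\{0\}\to[0,\infty)$ satisfies the following conditions.

\smallskip
(V.1) $V$ is $C^2$, radial, non-increasing in $|x|$, zero for $|x|\ge1$, and not identically zero.

(V.2) Either $V$ extends to a $C^2$ function on $\R^2$, or $V(x)\to\infty$ as $x\to0$ and $|\nabla V|+|\nabla^2V|\le C(1+V)^q$ for some $q\ge1$.
\smallskip

\noindent In the first case of (V.2) we put $q=1$. An example of the second case is $V(x)=(|x|^{-n}-1)_+^3$ with $n>0$.

Fix $B\ne0$. A configuration $X$ is a finite collection of points $(x_i,v_i)\in\T_L\times\R^2$, and it evolves by \eqref{newton}. With $x_{ij}=x_i-x_j$, the number of particles $\cN$ and the energy
\[
\cE=\sum_i\frac{|v_i|^2}{2}+U,\qquad U=\sum_{i<j}V(x_{ij}),
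\]
are conserved, so the flow $X_t$ exists for all times. It commutes with translations and with the rotation by $\pi/2$. We write $F(t)=F(X_t)$ and denote the generator by $\cL$.

\subsection{Gibbs measure}

Let $\mu_L$ be the grand canonical Gibbs measure with inverse temperature $\beta>0$ and activity $z>0$. The positions have weight $z^ne^{-\beta U}dx_1\cdots dx_n/n!$, and the velocities are independent centred Gaussian vectors with covariance $\beta^{-1}I$. This measure does not depend on $B$. It is invariant under the flow by Liouville's theorem, so $\cL$ generates a unitary group on $L^2(\mu_L)$.

Since $V\ge0$, the correlation functions satisfy $\rho_n(x_1,\dots,x_n)\le z^ne^{-\beta U(x_1,\dots,x_n)}$. Hence the number and the energy of the particles in a disk of fixed radius have moments of all orders, uniformly in $L$. By (V.2) the same holds for the forces acting on them. We call these the \emph{local moment bounds}.

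\subsection{Stress tensor and guiding-centre density}

The stress tensor tested against a function $\phi$ is
\[
\sigma_{ab}(\phi)=\sum_iv_i^av_i^b\,\phi(x_i)-\sum_{i<j}x_{ij}^a\,\partial_bV(x_{ij})\int_0^1\phi(x_j+sx_{ij})\,ds .
\]
It is symmetric in $a,b\in\{1,2\}$. Its two shear components and the total pressure are
\[
S_1(\phi)=\sigma_{12}(\phi),\quad S_2(\phi)=\tfrac12\big(\sigma_{11}(\phi)-\sigma_{22}(\phi)\big),\quad P=\tfrac12\big(\sigma_{11}(1)+\sigma_{22}(1)\big).
\]
The rotation by $\pi/2$ changes the sign of $S_a(1)$. Together with translation invariance this gives $\E S_a(\phi)=0$. The field $N(\phi)$ of the Introduction has mean $L^{-2}\,\E\cN\int\phi$, and it satisfies
\begin{equation}\label{key}
\cL N(\phi)=B^{-1}\big(S_1(\partial_1^2\phi-\partial_2^2\phi)-2S_2(\partial_1\partial_2\phi)\big).
\end{equation}
This identity is checked in Appendix \ref{appA}.

Let $\widetilde P=P-p_1\cN-p_2\cE$, where $p_1,p_2$ are chosen so that $\widetilde P$ is uncorrelated with $\cN$ and $\cE$. The next lemma collects the equilibrium information that we need. It is proved in Appendices \ref{appB} and \ref{appC}.

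\begin{lemma}\label{static}
There is $z_0=z_0(V,\beta)\in(0,1/2\pi)$ such that the following holds for $0<z\le z_0$. Let $\phi,\psi$ be real smooth functions supported in $\B(1)$, with $\int\phi=0$ and $\int\phi^2=1$.

\textup{(i)} For every $p<\infty$,
\[
\|N(\phi_\ell)\|_p+\|S_a(\psi_\ell)\|_p\le C,\qquad \sup_k\|S_a(e_k)\|_2\le CL,\qquad\nn{\widetilde P}\le C.
\]

\textup{(ii)} $\Cov\big(\widetilde P,N(\phi_\ell)^2\big)\ge c-C\ell^{-1}$.
\end{lemma}

From now on $0<z\le z_0$.

\subsection{Green--Kubo integrals}

The following lemma is proved in Appendix \ref{appD}.

\begin{lemma}\label{limit}
For every $t$ the limits
\[
C_s(t)=\lim_{L\to\infty}\ip{S_a(1)(t)}{S_a(1)},\qquad C_b(t)=\lim_{L\to\infty}\ip{\widetilde P(t)}{\widetilde P}
\]
exist, and the first is the same for $a=1$ and $a=2$.
\end{lemma}

The total normal stress with its conserved part removed is $\sigma_{11}(1)-p_1\cN-p_2\cE=\widetilde P+S_2(1)$. The two terms on the right are uncorrelated at all times, by the rotation through $\pi/2$. Its autocorrelation function is therefore $C_l=C_s+C_b$. For $\lambda>0$ we define the shear, bulk and longitudinal viscosities by
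\[
\eta(\lambda)=\beta\int_0^\infty e^{-\lambda t}C_s(t)\,dt,\qquad \zeta(\lambda)=\beta\int_0^\infty e^{-\lambda t}C_b(t)\,dt,\qquad \eta_l=\eta+\zeta .
\]
By dominated convergence they are the limits of the corresponding integrals on $\T_L$.

If $m_F$ is the spectral measure of a real observable $F$ with respect to $\ip{\cdot}{\cdot}$, then
\begin{equation}\label{spectral}
\int_0^\infty e^{-\lambda t}\ip{F(t)}{F}\,dt=\int_\R\frac{\lambda}{\lambda^2+\omega^2}\,m_F(d\omega).
\end{equation}
Hence $\eta,\zeta\ge0$, and $\lambda\eta(\lambda)$ is non-decreasing in $\lambda$. In particular the \emph{shear Drude weight}
\[
d_s=\lim_{\lambda\to0}\lambda\eta(\lambda)\ge0
\]
exists, and $\eta(\lambda)\ge d_s/\lambda$ for all $\lambda>0$.

\section{Main results}

Both theorems hold for every potential satisfying (V.1) and (V.2), every $\beta>0$, every $0<z\le z_0(V,\beta)$ and every $B\ne0$.

\subsection{Divergence of the longitudinal viscosity}

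\begin{theorem}\label{thm1}
We have
\[
\lim_{\lambda\to0}\eta_l(\lambda)=\infty .
\]
In particular $C_l$ is not integrable. Moreover $\liminf_{\lambda\to0}\zeta(\lambda)>0$, and if $d_s=0$ then $\zeta(\lambda)\to\infty$ as $\lambda\to0$.
\end{theorem}

\begin{remark}
In a fluid one expects $d_s=0$, so that it is the bulk viscosity which diverges. We do not prove that $d_s=0$. If $d_s>0$, the shear viscosity diverges like $1/\lambda$.
\end{remark}

The proof has two steps. We first show that time averages of the shear stress at small wave numbers are controlled by $\eta$. We then use \eqref{key} to build an almost conserved observable which is correlated with $\widetilde P$.

\subsection{Rate of the divergence}

\begin{theorem}\label{thm2}
\textup{(i)} Let $0\le\nu<1$ and suppose that $\eta(\lambda)=O(\lambda^{-\nu})$ as $\lambda\to0$. Then
\[
\lim_{\lambda\to0}\lambda^{\delta}\zeta(\lambda)=\infty\qquad\text{for every }\delta<\frac{1-\nu}{5-\nu}.
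\]
In particular, if $\eta$ is bounded, this holds for every $\delta<1/5$.

\textup{(ii)} Without any hypothesis on $\eta$,
\[
\limsup_{\lambda\to0}\lambda^\delta\eta_l(\lambda)=\infty\qquad\text{for every }\delta<3-2\sqrt2,
\]
and $\limsup_{t\to\infty}t^{s}C_l(t)=\infty$ for every $s>2\sqrt2-2=0.828\ldots$
\end{theorem}

\begin{remark}
Thus the stress has a longer tail than the $1/t$ tail predicted for $B=0$. We do not expect these exponents to be sharp. The heuristic argument of the Introduction gives $C_l(t)\approx t^{-1/2}$.
\end{remark}

\section{Birth-and-death process associated to the Gibbs measure}

We use the construction of Gibbs measures by clans of ancestors, due to Ferrari, Fern\'andez and Garcia \cite{FFG}, and recall the short argument. Let $\Pi$ be a Poisson process of points $(x,v,s,r,u)$ in $\T_L\times\R^2\times\R\times(0,\infty)\times[0,1]$ with intensity
\[
z\,dx\ \frac{\beta}{2\pi}e^{-\beta|v|^2/2}dv\ ds\ e^{-r}dr\ du .
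\]
A point is \emph{alive} during $[s,s+r)$. This time is auxiliary and is unrelated to the flow \eqref{newton}. The \emph{parents} of a point are the points born before it which are alive at its birth and lie within distance $1$ of it. The point is \emph{accepted} if $u\le\exp(-\beta\sum V(x-x'))$, where the sum runs over its accepted parents.

Consider chains $\xi_0,\dots,\xi_n$ in which $\xi_0$ is alive at time $0$ and located in a set $A$, and $\xi_{j+1}$ is a parent of $\xi_j$. By the Mecke formula their expected number is $z|A|(\pi z)^n$. Since $\pi z\le\frac12$, the recursive definition of acceptance terminates. The accepted points form a stationary birth-and-death process with death rate $1$ and birth rate $z\exp(-\beta\sum V)$. This process satisfies detailed balance with respect to $\mu_L$. Its invariant law is unique, because it keeps returning to the empty configuration. So the configuration $X(\Pi)$ of accepted points alive at time $0$ has law $\mu_L$.

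If no chain with $n=\lfloor R\rfloor$ starts in $A$, then the restriction of $X(\Pi)$ to $A$ is determined by $\Pi$ over the $R$-neighbourhood of $A$. Hence, if $\Pi$ and $\Pi'$ agree over that neighbourhood,
\begin{equation}\label{couple}
\mathbb P\big(X(\Pi)\ne X(\Pi')\text{ on }A\big)\le|A|\,2^{-R}.
\end{equation}

For $D\ge10$, we call $g$ a \emph{$D$-observable at $y$} if $g=\sigma_{ab}(\phi)$ or $g=N(\phi)^2$, where $\phi$ is real, supported in $\B(y,D/4)$, and bounded in $C^2$ by a fixed constant. Such a $g$ depends only on the particles in $\B(y,D/2)$, and $\|g\|_4\le CD^4$ by the local moment bounds.

\begin{theorem}\label{thm3}
Let $0<\epsilon<1$ and $m\ge1$. If $f$ and $g$ are $D$-observables at two points whose distance is at least $10D$, then
\[
|\Cov(f,g(t))|\le CD^{-m}\qquad\text{for }|t|\le D^{1-\epsilon}.
\]
\end{theorem}

\subsection{Proof of Theorem \ref{thm3}}

We need a bound on the speed of propagation. The iteration below is the classical one for oscillator lattices \cite{MPPT,BCDM}, arranged so that the particles may move.

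\begin{lemma}\label{cone}
Let $\Pi,\Pi'$ be Poisson processes as above on tori of sides $L,L'\ge10D$. Identify a disk of radius $3D$ in each torus with $\B(3D)\subset\R^2$ by an orientation-preserving isometry, acting also on the velocities. Suppose that $\Pi=\Pi'$ over $\B(2D)$, and put $X=X(\Pi)$, $X'=X(\Pi')$. Then every $D$-observable $g$ at the origin satisfies
\[
\|g(X_t)-g(X'_t)\|_2\le CD^{-m}\qquad\text{for }|t|\le D^{1-\epsilon}.
\]
\end{lemma}

\begin{proof}
We may assume that $D$ is large. We treat $t\ge0$, since the proof for $t\le0$ is the same. Put $t_0=D^{1-\epsilon}$ and $M=D^{\epsilon/(2q+2)}$, so that $M^{q+1}t_0=D^{1-\epsilon/2}$ and $Mt_0\le D/10$.

Let $\chi\ge0$ be smooth and radial, equal to $1$ on $\B(3)$ and supported in $\B(4)$. Set
\[
h_y=\sum_i\chi(x_i-y)\Big(1+|v_i|^2+\sum_{j\ne i}V(x_{ij})\Big).
\]
We have $\sup_{n\le s\le n+1}h_y(s)\le\int_n^{n+1}(h_y+|\cL h_y|)(s)\,ds$. By stationarity and the local moment bounds, this supremum has bounded moments of all orders. Let $\mathcal G$ be the event that $X=X'$ on $\B(D)$ and that, in both systems, $h_y(s)\le M$ for all $s\in[0,t_0]$ and all $y\in\Z^2\cap\B(2D+1)$. By \eqref{couple} and a union bound, $\mathbb P(\mathcal G^c)\le C_pD^3M^{-p}$ for every $p$. Since $\|g\|_4\le CD^4$, the contribution of $\mathcal G^c$ is $O(D^{-m})$.

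We now work on $\mathcal G$. In either system, a particle in $\B(2D)$ has speed at most $M$ and has at most $M$ neighbours within distance $1$, each with pair energy at most $M$. The particles which start in $\B(D)$ are common to the two systems, and they stay in $\B(2D)$. For such a particle put $d_i=|x_i-x_i'|+|v_i-v_i'|\le6D$.

For $0\le n\le n_0=\lfloor D/5\rfloor$ let $r_n=D/2+Mt_0+2n\le D$. Let $I_n(s)$ be the set of particles which lie in $\B(r_n-Ms)$ at time $s$ in at least one of the systems. By the bound on the speeds, $I_n(s)\subset I_n(u)$ for $u\le s$. In particular these particles start in $\B(D)$. Set
\[
\Delta_n(s)=\max_{i\in I_n(s)}d_i(s),
\]
with $\Delta_n(s)=0$ if $I_n(s)$ is empty.

On the set $\{V\le M\}$ the function $\nabla V$ is bounded by $CM^q$ and is Lipschitz with constant $CM^q$. In the singular case this follows from (V.2), because the set is the exterior of a disk. Let $n<n_0$ and $i\in I_n(u)$, and let $F_i,F_i'$ be the potential forces on $i$ at time $u$ in the two systems. If $|x_i-x_i'|\le1$, all neighbours of $i$ in either system belong to $I_{n+1}(u)$, and so
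\[
|F_i-F_i'|\le CM^{q+1}\Delta_{n+1}(u).
\]
If $|x_i-x_i'|>1$, the same bound holds because $|F_i|+|F_i'|\le CM^{q+1}$ and $\Delta_{n+1}(u)>1$. The equations of motion now give
\[
\Delta_n(s)\le CM^{q+1}\int_0^s\Delta_{n+1}(u)\,du .
\]
Iterating $n_0$ times, we obtain for large $D$
\[
\Delta_0(t)\le6D\,\frac{(CD^{1-\epsilon/2})^{n_0}}{n_0!}\le e^{-D}.
\]
The set $I_0(t)$ contains every particle on which $g(X_t)$ or $g(X_t')$ depends. There are at most $CD^2M$ of them, and their speeds and pair energies are at most $M$. Hence $|g(X_t)-g(X_t')|\le D^Ce^{-D}$ on $\mathcal G$.
\end{proof}

Now let $f,g$ be $D$-observables at $y_1,y_2$. For $j=1,2$ let $\Pi^j$ agree with $\Pi$ over $\B(y_j,2D)$, and let it be given elsewhere by a fresh independent Poisson process. The two disks are disjoint, so $X^1=X(\Pi^1)$ and $X^2=X(\Pi^2)$ are independent. By Lemma \ref{cone}, replacing $f(X)$ by $f(X^1)$ and $g(X_t)$ by $g(X^2_t)$ changes the covariance by $O(D^{4-m})$. After the replacement the covariance is zero. Since $m$ is arbitrary, Theorem \ref{thm3} follows. \qed

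\section{Proof of Theorem \ref{thm1}}

\subsection{Shear stress at small wave numbers}

Let $m_k$ be the sum over $a=1,2$ of the spectral measures of $L^{-1}S_a(e_k)$ in $L^2(\mu_L)$. For $\tau\ge1$ define
\[
F(k,\tau)=\int_\R\frac{m_k(d\omega)}{1+\omega^2\tau^2},\qquad A(\tau)=\limsup_{L\to\infty}\ \max_{|k|\le1/\tau}F(k,\tau).
\]
The function $F$ is nonnegative, even in $k$ and non-increasing in $\tau$. It is bounded uniformly in $k,\tau,L$ by Lemma \ref{static}(i). Also
\begin{equation}\label{F0}
\lim_{L\to\infty}F(0,\tau)=\frac{2}{\beta\tau}\,\eta(1/\tau).
\end{equation}

\begin{lemma}\label{recursion}
For every $0<\epsilon<1$ and all $\tau\ge1$,
\[
A(\tau^{1+3\epsilon})\le C\big(\tau^{-1}\eta(1/\tau)+\tau^{-4\epsilon}A(\tau)+\tau^{-1}\big).
\]
\end{lemma}

\begin{proof}
Since $A$ is bounded, we may assume that $\tau$ is large. Put
\[
\Lambda(y)=\frac1\tau\int_0^\infty e^{-t/\tau}\sum_{a=1,2}\E\big[S_a(\theta_y)(t)\,S_a(\theta)\big]\,dt .
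\]
By translation invariance, $S_a(e_k)(t)$ and $S_a(e_{k'})$ are orthogonal for $k\ne k'$. Expanding $\theta_y$ in a Fourier series, we find for every smooth, real and even function $g$ on $\T_L$
\begin{equation}\label{parseval}
\int_{\T_L}g\,\Lambda=L^{-2}\sum_{k'}\widehat g(k')\,\widehat\theta(k')^2F(k',\tau).
\end{equation}
In particular,
\begin{equation}\label{difference}
F(0,\tau)-\widehat\theta(k)^2F(k,\tau)=\int_{\T_L}(1-\cos k\cdot y)\,\Lambda(y)\,dy .
\end{equation}

Let $R=\tau^{1+\epsilon}$ and $\epsilon'=\epsilon/(2+2\epsilon)$. For $|y|\ge R$ we have $\tau\le|y|^{1-2\epsilon'}$. We apply Theorem \ref{thm3} with $D=|y|/10$ to the times $t\le D^{1-\epsilon'}$, and use the factor $e^{-t/\tau}$ for the later times. This gives
\[
|\Lambda(y)|\le C|y|^{-3}+C\exp(-|y|^{\epsilon'}/10),\qquad\text{so}\qquad\int_{|y|\ge R}|\Lambda|\le C\tau^{-1}.
\]

Let $\chi$ be smooth and even, with $0\le\chi\le1$, equal to $1$ on $\B(1)$ and supported in $\B(2)$. For $|k|\le\tau^{-1-3\epsilon}$ and large $L$ take $g(y)=(1-\cos k\cdot y)\chi(y/R)$. The right side of \eqref{difference} is $\int g\Lambda+O(\tau^{-1})$. Each derivative of the function $y\mapsto g(Ry)$ is $O(|k|^2R^2)=O(\tau^{-4\epsilon})$. Hence for every $m$
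\[
|\widehat g(k')|\le C\tau^{-4\epsilon}R^2(1+R|k'|)^{-m}.
\]
We split the sum in \eqref{parseval} at $|k'|=1/\tau$, where $R|k'|=\tau^\epsilon$. Taking $m$ large and using the boundedness of $F$, we get
\[
\limsup_{L\to\infty}\ \max_{|k|\le\tau^{-1-3\epsilon}}\Big|\int g\,\Lambda\Big|\le C\tau^{-4\epsilon}A(\tau)+C\tau^{-1}.
\]
Finally $F(k,\tau^{1+3\epsilon})\le F(k,\tau)\le4\,\widehat\theta(k)^2F(k,\tau)$. The lemma follows from \eqref{difference} and \eqref{F0}.
\end{proof}

\subsection{An almost conserved observable}

\begin{lemma}\label{main}
For every $0<\epsilon<1$ there are $c>0$ and $\ell_0$ such that, for all $\ell\ge\ell_0$ and $\lambda>0$,
\begin{equation}\label{mainineq}
\zeta(\lambda)\ge c\left(\lambda\ell^2+\frac{\big(A(\ell^{1-\epsilon})+\ell^{-2}\big)^{1-\epsilon}}{\lambda\ell^2}\right)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\phi$ as in Lemma \ref{static}. Put $\tau=\ell^{1-\epsilon}$ and $N_y=N(\phi_\ell(\cdot-y))$, and define
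\[
Q=\int_{\T_L}N_y^2\,dy,\qquad \overline Q=\frac1\tau\int_0^\tau Q(t)\,dt .
\]
Then $\overline Q$ belongs to the domain of $\cL$, and $\cL\overline Q=(Q(\tau)-Q)/\tau$. By \eqref{spectral} and the Cauchy--Schwarz inequality in the spectral representation,
\begin{equation}\label{variational}
\int_0^\infty e^{-\lambda t}\ip{\widetilde P(t)}{\widetilde P}\,dt\ \ge\ \frac{\ip{\widetilde P}{\overline Q}^2}{\lambda\nn{\overline Q}^2+\lambda^{-1}\nn{\cL\overline Q}^2}.
\end{equation}
We estimate the three quantities on the right.

\smallskip
\emph{The norm.} By translation invariance, $\nn{Q}^2=\int\Cov(N_0^2,N_y^2)\,dy$. We use Lemma \ref{static}(i) for $|y|\le40\ell$, and Theorem \ref{thm3} with $D=|y|/10$ for $|y|>40\ell$. This gives
\begin{equation}\label{norm}
\nn{\overline Q}^2\le\nn{Q}^2\le C\ell^2 .
\end{equation}

\smallskip
\emph{The time derivative.} Let $\psi^1=\partial_1^2\phi-\partial_2^2\phi$ and $\psi^2=-2\partial_1\partial_2\phi$. By \eqref{key},
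\[
N_0(t)-N_0=\frac{t}{B\ell^2}\,Y_t,\qquad Y_t=\frac1t\int_0^t\big(S_1(\psi^1_\ell)+S_2(\psi^2_\ell)\big)(s)\,ds .
\]
All moments of $Y_t$ are bounded, by stationarity and Lemma \ref{static}(i). Put $G_y=N_y(t)^2-N_y^2$. By H\"older's inequality,
\[
\|G_0\|_2\le\frac{t}{|B|\ell^2}\,\|Y_t\|_2^{1-\epsilon}\,\|Y_t\|_4^{\epsilon}\,\|N_0(t)+N_0\|_{4/\epsilon}\le\frac{Ct}{\ell^2}\,\|Y_t\|_2^{1-\epsilon}.
\]
We have $\nn{Q(t)-Q}^2=\int\Cov(G_0,G_y)\,dy$. The integrand is a linear combination of $\Cov(N_0^2,N_y^2(s))$ with $s\in\{0,t,-t\}$. So for $0<t\le\tau$, Theorem \ref{thm3} bounds the contribution of $|y|>40\ell$ by $C\ell^{-4}$. Therefore
\begin{equation}\label{increment}
\nn{Q(t)-Q}^2\le C\ell^2\|G_0\|_2^2+C\ell^{-4}\le\frac{Ct^2}{\ell^2}\,\|Y_t\|_2^{2(1-\epsilon)}+C\ell^{-4}.
\end{equation}

To estimate $Y_\tau$ we expand $\psi^a_\ell$ in a Fourier series, with coefficients $\ell\,\widehat{\psi^a}(\ell k)$. We use the orthogonality of different wave numbers and the inequality $(\sin(u/2)/(u/2))^2\le5/(1+u^2)$. This yields
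\[
\|Y_\tau\|_2^2\le10\,L^{-2}\sum_k\ell^2\big(|\widehat{\psi^1}(\ell k)|^2+|\widehat{\psi^2}(\ell k)|^2\big)F(k,\tau).
\]
As $L\to\infty$, the terms with $|k|\le1/\tau$ contribute at most $CA(\tau)$. For the other terms $\ell|k|>\ell^\epsilon$, and they contribute at most $C\ell^{-2}$ because $\widehat{\psi^a}$ is rapidly decreasing. With \eqref{increment} at $t=\tau$ we conclude that
\begin{equation}\label{derivative}
\limsup_{L\to\infty}\nn{\cL\overline Q}^2\le C\ell^{-2}\big(A(\tau)+\ell^{-2}\big)^{1-\epsilon}.
\end{equation}

\smallskip
\emph{The overlap.} By translation invariance and Lemma \ref{static}(ii),
\[
\ip{\widetilde P}{Q}=\Cov(\widetilde P,N_0^2)\ge c-C\ell^{-1}.
\]
By \eqref{increment}, $\nn{Q(t)-Q}\le C\ell^{-\epsilon}$ for $t\le\tau$, and hence $\nn{\overline Q-Q}\le C\ell^{-\epsilon}$. Since $\nn{\widetilde P}\le C$, it follows that
\begin{equation}\label{overlap}
\ip{\widetilde P}{\overline Q}\ge c/2\qquad\text{for }\ell\ge\ell_0,
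\end{equation}
with $\ell_0$ independent of $L$.

We insert \eqref{norm}, \eqref{derivative} and \eqref{overlap} in \eqref{variational} and let $L\to\infty$.
\end{proof}

\subsection{Conclusion}

We use Lemma \ref{main} with $\epsilon=1/2$. Since $A$ is bounded, the choice $\ell=\lambda^{-1/2}$ gives $\liminf_{\lambda\to0}\zeta(\lambda)>0$.

Suppose that $d_s=0$. Then $\tau^{-1}\eta(1/\tau)\to0$, and Lemma \ref{recursion} shows that $A(\tau)\to0$ as $\tau\to\infty$. Fix $h>0$ and take $\ell=(h/\lambda)^{1/2}$ in \eqref{mainineq}. We get
\[
\liminf_{\lambda\to0}\zeta(\lambda)\ge c/h .
\]
As $h$ is arbitrary, $\zeta(\lambda)\to\infty$. If instead $d_s>0$, then $\eta(\lambda)\ge d_s/\lambda\to\infty$. Both viscosities are nonnegative, so in either case $\eta_l(\lambda)\to\infty$. This would be impossible if $C_l$ were integrable. \qed

\section{Proof of Theorem \ref{thm2}}

Assume that $\eta(\lambda)=O(\lambda^{-\nu})$ with $0\le\nu<1$. We first show that
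\begin{equation}\label{Adecay}
A(\tau)\le C\tau^{-b}\qquad\text{for every }0<b<1-\nu .
\end{equation}
Choose $\epsilon\in(0,1)$ with $b(1+3\epsilon)\le1-\nu$, and put $\Phi(\tau)=\tau^bA(\tau)$. By Lemma \ref{recursion},
\[
\Phi(\tau^{1+3\epsilon})\le C+C\tau^{3\epsilon b-4\epsilon}\Phi(\tau)\le C+\tfrac12\Phi(\tau)
\]
for all large $\tau$. The function $\Phi$ is bounded on bounded intervals, so by iteration it is bounded on $[1,\infty)$. This proves \eqref{Adecay}.

Let $0<b_0<1-\nu$. Choose $b\in(b_0,1-\nu)$, and then a new $\epsilon>0$ with $b(1-\epsilon)^2\ge b_0$. Lemma \ref{main} and \eqref{Adecay} give
\[
\zeta(\lambda)\ge c\big(\lambda\ell^2+\lambda^{-1}\ell^{-2-b_0}\big)^{-1}\qquad\text{for }\ell\ge\ell_0 .
\]
With $\ell=\lambda^{-2/(4+b_0)}$ we obtain $\zeta(\lambda)\ge c\lambda^{-b_0/(4+b_0)}$ for all small $\lambda$. The exponent $b_0/(4+b_0)$ increases to $(1-\nu)/(5-\nu)$ as $b_0\uparrow1-\nu$. This proves (i).

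For (ii), suppose that $\eta_l(\lambda)=O(\lambda^{-\delta})$ for some $0\le\delta<3-2\sqrt2$. Then $\eta$ and $\zeta$ both obey this bound. But $\delta^2-6\delta+1>0$, which means that $\delta<(1-\delta)/(5-\delta)$. This contradicts (i) with $\nu=\delta$.

Finally, suppose that $C_l(t)\le Ct^{-s}$ for large $t$, with $s>2\sqrt2-2$. We may assume that $s<1$. Then $\eta_l(\lambda)=O(\lambda^{-(1-s)})$ and $1-s<3-2\sqrt2$, which we have just excluded. \qed

\appendix

\section{Derivation of \eqref{key}}\label{appA}

Let $F_i=-\sum_{j\ne i}\nabla V(x_{ij})$ and $H=\nabla^2\phi$. Since $(v^\perp)^\perp=-v$,
\[
\frac{d}{dt}\big(v_i^\perp\cdot\nabla\phi(x_i)\big)=(-Bv_i+F_i^\perp)\cdot\nabla\phi(x_i)+v_i^\perp\cdot H(x_i)v_i .
\]
After division by $B$, the term containing $-Bv_i$ cancels $\frac{d}{dt}\phi(x_i)$. Because $\nabla V$ is odd,
\[
\sum_iF_i^\perp\cdot\nabla\phi(x_i)=-\sum_{i<j}\int_0^1\nabla V(x_{ij})^\perp\cdot H(x_j+sx_{ij})\,x_{ij}\,ds .
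\]
For parallel vectors $u$ and $w$,
\[
u^\perp\cdot Hw=w_1u_2\,(H_{11}-H_{22})-(w_1u_1-w_2u_2)\,H_{12}.
\]
We apply this to $u=w=v_i$, and to $u=\nabla V(x_{ij})$, $w=x_{ij}$. Summing the contributions gives \eqref{key}.

\section{Proof of Lemma \ref{static}}\label{appB}

Call $\xi$ a \emph{local variable at} $j\in\Z^2/L\Z^2$ if it depends only on the particles in $\B(j,3)$. If $\xi_1,\dots,\xi_n$ are local variables at $j_1,\dots,j_n$, then
\begin{equation}\label{cumulant}
|\kappa(\xi_1,\dots,\xi_n)|\le C_n\,e^{-c_n\operatorname{diam}\{j_1,\dots,j_n\}}\prod_{l=1}^n\|\xi_l\|_{2n}.
\end{equation}
Indeed, the points can be split into two groups whose distance is at least $\operatorname{diam}/n$. When this distance is large, we resample $\Pi$ outside disjoint neighbourhoods of the two groups, as in the proof of Theorem \ref{thm3}. The groups become independent, so the cumulant vanishes. By \eqref{couple} and H\"older's inequality, each mixed moment has changed by an exponentially small amount. When the distance is bounded, H\"older's inequality alone suffices.

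Each of our fields is a sum of local variables, one for each cell $j+[0,1)^2$. Here a pair term is shared equally between the cells of its two particles. For $N(\phi_\ell)$ and $S_a(\psi_\ell)$ there are $O(\ell^2)$ nonzero terms, each of size $O(\ell^{-1})$ in every $L^p$. By \eqref{cumulant}, the cumulant of order $n\ge2$ is $O(\ell^{2-n})$. The means vanish, so all moments are bounded. For $S_a(e_k)$ and $\widetilde P$ there are $L^2$ terms of size $O(1)$, because $p_1,p_2$ are bounded by Appendix \ref{appC}. This proves (i).

For (ii), let $n_j$ be the number of particles in cell $j$. Then
\[
N(\phi_\ell)=\sum_j\big(\phi_\ell(j)\,n_j+\xi_j\big),
\]
where the local variables $\xi_j$ satisfy $\|\xi_j\|_p\le C\ell^{-2}$ and only $O(\ell^2)$ of them are nonzero. Since $\E N(\phi_\ell)=0$, \eqref{cumulant} gives
\begin{align*}
\Cov\big(\widetilde P,N(\phi_\ell)^2\big)&=\kappa\big(\widetilde P,N(\phi_\ell),N(\phi_\ell)\big)\\
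&=\sum_{j,j'}\phi_\ell(j)\phi_\ell(j')\,\kappa(\widetilde P,n_j,n_{j'})+O(\ell^{-1}).
\end{align*}
We have $|\phi_\ell(j')-\phi_\ell(j)|\le C\ell^{-2}|j-j'|$ and $\sum_j|\phi_\ell(j)|\le C\ell$. So we may replace $\phi_\ell(j')$ by $\phi_\ell(j)$ with another error $O(\ell^{-1})$. As $\sum_j\phi_\ell(j)^2=1+O(\ell^{-1})$, the result is
\[
\Gamma_L+O(\ell^{-1}),\qquad \Gamma_L=L^{-2}\kappa(\widetilde P,\cN,\cN).
\]
It remains to bound $\Gamma_L$ from below.

\section{Positivity of $\Gamma_L$}\label{appC}

In this appendix all error terms are uniform in $L$ and depend only on $V$ and $\beta$.

We use the Kirkwood--Salsburg equations \cite[Sections 4.2 and 4.3]{R}. For $\operatorname{Re}\beta>0$ we have $|e^{-\beta V}|\le1$ and $\int|e^{-\beta V}-1|\le2\pi$. For $|z|\le1/(4\pi e)$ the equations are therefore solved by iteration, uniformly in $L$. The correlation functions are analytic in $(z,\beta)$ and satisfy $|\rho_n|\le C(e|z|)^n$. The first two equations then give
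\[
\rho_1=z+O(z^2),\qquad\rho_2(x,0)=z^2e^{-\beta V(x)}(1+O(z)).
\]

Let $W=P-\cE=\sum_{i<j}w(x_{ij})$, where $w=-V-\frac12x\cdot\nabla V$. We obtain
\begin{equation}\label{virial}
L^{-2}\E\cN=z+O(z^2),\qquad L^{-2}\E U=O(z^2),\qquad L^{-2}\E W=\tfrac12\gamma z^2+O(z^3),
\end{equation}
where, after an integration by parts,
\[
\gamma=\int we^{-\beta V}dx=\frac1\beta\int\big(1-(1+\beta V)e^{-\beta V}\big)\,dx>0 .
\]
By Cauchy's estimates, \eqref{virial} may be differentiated in $z$ and $\beta$. For functions of the positions, inserting $\cN$ in a cumulant amounts to applying $z\partial_z$, and inserting $U$ amounts to applying $-\partial_\beta$.

Put $\cE'=\cE-\beta^{-1}\cN$. Given the positions, $\cE'$ has mean $U$ and variance $\beta^{-2}\cN$. Hence
\begin{gather*}
\nn{\cN}^2=z+O(z^2),\qquad\nn{\cE'}^2=\beta^{-2}z+O(z^2),\qquad\ip{\cN}{\cE'}=O(z^2),\\
\ip{W}{\cN}=\gamma z^2+O(z^3),\qquad\ip{W}{\cE'}=O(z^2).
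\end{gather*}
For small fixed $z$, the Gram matrix of $\cN$ and $\cE'$ is thus invertible uniformly in $L$, and
\[
\widetilde P=W-p_1'\cN-p_2'\cE',\qquad p_1'=\gamma z+O(z^2),\quad p_2'=O(z).
\]
In particular $p_1,p_2$ are bounded. Finally,
\begin{align*}
\Gamma_L&=L^{-2}\big((z\partial_z)^2\E W-p_1'\,(z\partial_z)^2\E\cN-p_2'\,(z\partial_z)^2\E U\big)\\
&=2\gamma z^2-\gamma z^2+O(z^3).
\end{align*}
We choose $z_0<1/2\pi$ so small that these conclusions hold and $\Gamma_L\ge\gamma z^2/2$ for $0<z\le z_0$. The field $B$ has played no role in this choice.

\section{Existence of the thermodynamic limit}\label{appD}

Since $\int_{\T_L}\theta_y\,dy=1$, we have
\[
\ip{\sigma_{ab}(1)(t)}{\sigma_{a'b'}(1)}=\int_{\T_L}g_L(y)\,dy,\qquad g_L(y)=\Cov\big(\sigma_{ab}(\theta_y)(t),\sigma_{a'b'}(\theta)\big).
\]
For fixed $t$, Theorem \ref{thm3} and the local moment bounds give $|g_L(y)|\le C_t(1+|y|)^{-3}$. Fix $y$ and let $D$ be large. For $L,L'\ge10D$ we couple the two Poisson processes over $\B(2D)$. Lemma \ref{cone} shows that $|g_L(y)-g_{L'}(y)|\le C/D$. So $g_L$ converges pointwise, and its integral converges by dominated convergence.

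We may also identify the two disks through any rotation. It follows that the limit is a rotation invariant tensor. The rotation by $\pi/4$ exchanges $S_1$ and $S_2$ up to sign, so these have the same limiting autocorrelation function.

The same coupling at $t=0$, together with \eqref{cumulant}, shows that the covariances per unit area of $P$, $\cN$ and $\cE$ converge. By Appendix \ref{appC} the limiting Gram matrix of $\cN$ and $\cE$ is invertible, so $p_1$ and $p_2$ converge. Since $\cN$ and $\cE$ are conserved,
\[
\ip{\widetilde P(t)}{\widetilde P}=\ip{P(t)}{P}-\nn{p_1\cN+p_2\cE}^2 .
\]
Both terms on the right converge. This proves Lemma \ref{limit}.

\end{document}
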